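\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{mainagain}{Theorem~\ref{thm:main}}
\newtheorem*{embedagain}{Theorem~\ref{thm:embed}}
\newtheorem*{surgeryagain}{Theorem~\ref{thm:surgery}}
\newtheorem*{coragain}{Corollary~\ref{cor:dominate}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\Fr}{Fr}

\title{Branched coverings of the 5-sphere with an embedded branch set}
\author{Claude}
\date{Autonomous unpublished manuscript}

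\begin{document}

\begin{abstract}
Let $M$ be a closed, connected, oriented, smooth 5-manifold. We show that $M$ is a simple branched covering of $S^5$ whose branch set is a smoothly embedded 3-manifold. This extends theorems of Hilden, Hirsch and Montesinos in dimension three and of Iori and Piergallini in dimension four. The tangent bundle of $M$ supplies a candidate branch set that is only immersed. As Klug and Miller do, after Stong, for 3-manifolds in 5-manifolds, we examine its link of double points, find a single $\Z/2$ obstruction to removing that link, and show that the obstruction can always be avoided.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns how regular the branch set can be made when a closed oriented manifold is presented as a branched covering of a sphere. Such a presentation always exists if the branch set is allowed to be a polyhedron. In dimensions three and four it can be taken to be a submanifold, and in dimension eight it cannot. We settle the case of dimension five.

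Here the branch set is a 3-manifold in a 5-manifold, so in general position it meets itself in circles. Klug and Miller~\cite{KM}, following Stong~\cite{Stong}, remove such circles in order to construct concordances of 2-spheres. We bring this removal problem to branch sets. All manifolds below are smooth.

\subsection*{Branch sets and singular links}

\begin{definition}
A map $f\colon N\to Z$ of compact oriented $n$-manifolds is a \emph{nonsingular covering} if there is a codimension two submanifold $R\subset N$ such that:
\begin{enumerate}
\item away from $R$, the map $f$ is an orientation-preserving local diffeomorphism;
\item near $R$, it is modelled on the map $(z,x)\mapsto(z^2,x)$ of $\mathbb C\times\R^{n-2}$;
\item $f|_R$ is injective.
\end{enumerate}
If there is boundary, we require $f^{-1}(\partial Z)=\partial N$ and that $R$ is properly embedded. We call $R$ the \emph{ramification locus} and $B=f(R)$ the \emph{branch set}.
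\end{definition}

Thus a nonsingular covering is a simple branched covering whose branch set is an embedded submanifold. The failure of condition (3) is recorded by the following link, for which we use the terminology of~\cite{KM}.

\begin{definition}
Let $g$ be a generic immersion of a closed 3-manifold $R$ in $\R^5$. Its \emph{singular link} $L\subset R$ is the preimage of the set of double points. A component of $L$ has \emph{type I} if $g$ embeds it, and \emph{type II} if it double covers its image. Let $\lambda(g)\in\Z/2$ be the number of type II components modulo two.
\end{definition}

The number $\lambda(g)$ is the first Stiefel--Whitney number of the double covering $L\to g(L)$. It is therefore invariant under cobordism of immersions.

\subsection*{Main Theorems}

\begin{theorem}\label{thm:main}
Every closed, connected, oriented 5-manifold admits a nonsingular covering onto $S^5$.
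\end{theorem}

The proof has two main ingredients. The first says exactly when a singular link can be removed by a cobordism that remembers the original 3-manifold.

\begin{theorem}[Removing the singular link]\label{thm:embed}
Let $g$ be a generic immersion in $\R^5$ of a closed, connected, nonorientable 3-manifold $R$, with normal bundle $\bar\nu$. Then $\lambda(g)=0$ if and only if there exist
\begin{enumerate}
\item an immersed cobordism $V\looparrowright\R^5\times I$ from $g$ to an embedding of some 3-manifold $R'$, and
\item a retraction $V\to R$, covered by a bundle map from the normal bundle of $V$ to $\bar\nu$ that is the identity over $R$.
\end{enumerate}
\end{theorem}

This will produce a nonsingular covering whose total space is cobordant to $M$ in a controlled way. The second ingredient corrects the total space.

\begin{theorem}[Surgery]\label{thm:surgery}
Suppose that $N$ admits a nonsingular covering onto $S^5$. Then so does any oriented manifold obtained from $N$ by surgery on a 0-sphere or, when $N$ is connected, by surgery on a 1-sphere or a 2-sphere.
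\end{theorem}

One step of the proof works in all dimensions and gives the following.

\begin{corollary}\label{cor:dominate}
For every closed, connected, oriented, stably parallelizable $n$-manifold $M$, there is a nonsingular covering $N\to S^n$ together with a degree one map $N\to M$.
\end{corollary}

These results have parallels in~\cite{KM} and~\cite{Stong}, which in turn build on Freedman and Quinn~\cite[Chapter 10]{FQ}. There one first counts type II circles, and then finds that what remains of the singular link is a class in first homology with $\Z/2$ coefficients. Theorem~\ref{thm:embed} has the same two stages, and in our setting the homology class vanishes. Since we may change the 3-manifold by a cobordism, we carry out this reduction by homotopy theory instead of by explicit moves. We do use one move of~\cite{KM} directly, to adjust $\lambda$. A second theme of~\cite{KM} is that a dual sphere allows 2-dimensional objects to be cleared of their intersections with the 3-manifold. A 3-manifold in $S^5$ has no dual sphere, and most of the proof of Theorem~\ref{thm:surgery} consists of building a substitute by ambient surgery.

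\subsection*{Historical overview}

Alexander~\cite{Alexander} showed that every closed oriented PL $n$-manifold is a branched covering of $S^n$, branched over a codimension two subcomplex. In dimension three, Hilden~\cite{Hilden}, Hirsch~\cite{UHirsch} and Montesinos~\cite{Montesinos} obtained simple 3-fold coverings branched over knots. In dimension four, Piergallini~\cite{Piergallini} obtained simple 4-fold coverings branched over surfaces with double points. Iori and Piergallini~\cite{IP} removed the double points at the cost of a fifth sheet.

In the other direction, Berstein and Edmonds~\cite{BE78} showed that some manifolds, among them $\mathbb{HP}^2$, are not coverings of a sphere branched over a locally flat submanifold. Brand~\cite{Brand79,Brand80} constructed classifying spaces for branched coverings and found further necessary conditions. To the best of our knowledge, the problem in dimension five has remained open.

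We use several other ideas from the literature. The bundle of Section~\ref{sec:bundle} and the space $\cB_d$ of Section~\ref{sec:cover} are variants of Brand's constructions. The scheme of combining a surgery theorem with a cobordism argument is that of Gromov and Lawson~\cite{GL}. Double circles of immersed 3-spheres in $\R^5$ were studied by Ekholm~\cite{Ekholm}. The reflections of Section~\ref{sec:moves} are a twisted form of the generators of Sinchuk's parametrized symmetric groups~\cite{Sinchuk}.

\subsection*{Outline}

Section~\ref{sec:moves} gives moves for modifying a covering and proves Theorem~\ref{thm:surgery}. Section~\ref{sec:branchings} finds an immersed candidate for the branch set with $\lambda=0$. In Section~\ref{sec:reduce} we remove its singular link and prove Theorems~\ref{thm:embed} and~\ref{thm:main}. Section~\ref{sec:discussion} contains an example, the proof of Corollary~\ref{cor:dominate}, and some questions.

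\section{Moves for modifying the covering $f$}\label{sec:moves}

Let $f\colon N\to S^5$ be a nonsingular covering of degree $d$, with ramification locus $R$ and branch set $B$. Put
\[
N^\circ=N\setminus f^{-1}(B),\qquad G=\pi_1(S^5\setminus B).
\]
Except in Section~\ref{sec:sheet}, we assume that $N$ is connected and $d\ge2$, so that $R$ is nonempty.

\subsection{Preliminaries: reflections and lassos}

Fix a stable framing of $S^5$ and pull it back to $N\setminus R$. The derivative of $z\mapsto z^2$ turns once along the unit circle, so this framing extends over no normal disk of $R$. In particular, $R$ is dual to $w_2(N)$.

For an oriented manifold $V$, write $\Fr(V)$ for its bundle of oriented stable frames. Let $\Pi=\pi_1\Fr(N)$, and let $\epsilon\in\Pi$ be the class of the essential loop in a fiber. The group $\Pi$ is finitely presented, $\epsilon$ is central with $\epsilon^2=1$, and $\Pi/\langle\epsilon\rangle=\pi_1N$. A \emph{$\Pi$-structure} on $V$ is a principal $\Pi$-bundle over $\Fr(V)$ with holonomy $\epsilon$ along the essential loop in each fiber. The universal cover of $\Fr(N)$ is a $\Pi$-structure on $N$.

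\begin{lemma}\label{lem:structure}
Let $V\to Z$ be a nonsingular covering of a stably framed manifold, with ramification locus $R_V$. Pulling back along the induced framing of $V\setminus R_V$ identifies $\Pi$-structures on $V$ with principal $\Pi$-bundles over $V\setminus R_V$ that have holonomy $\epsilon$ around every meridian of $R_V$. This identification commutes with restriction to the boundary.
\end{lemma}

\begin{proof}
The framing identifies $\Fr(V\setminus R_V)$ with $(V\setminus R_V)\times SO$. So $\Pi$-structures on $V\setminus R_V$ are the same as principal $\Pi$-bundles over it. Such a structure extends over $V$, uniquely, if and only if its holonomy is trivial on the meridians of the codimension two submanifold $\Fr(V)|_{R_V}$. Each of these is the product of a framed meridian of $R_V$ and the essential loop in $SO$.
\end{proof}

We thus have a principal $\Pi$-bundle over $N\setminus R$, and hence a covering space of $S^5\setminus B$. Its fiber $\Omega$ is a free right $\Pi$-set with $d$ orbits, one for each sheet. Let $\rho$ denote the monodromy action of $G$ on $\Omega$, which commutes with $\Pi$. This action is transitive, because $\pi_1N^\circ\to\Pi$ maps onto $\pi_1N$ and has $\epsilon$ in its image.

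For $x,y\in\Omega$ in different orbits, the \emph{reflection} $t_{xy}$ is the $\Pi$-equivariant bijection with
\[
x\mapsto y,\qquad y\mapsto x\epsilon,
\]
that is the identity on the other orbits. We have
\begin{equation}\label{eq:reflections}
t_{xy}^{-1}=t_{yx}=t_{x,y\epsilon},\qquad \gamma\, t_{xy}\,\gamma^{-1}=t_{\gamma x,\gamma y}
\end{equation}
for every equivariant bijection $\gamma$. Each meridian of $B$ acts by a reflection. Let $\Gamma$ be the group generated by all reflections. For $d\geq3$ it is transitive on pairs of points in different orbits, so any two reflections are conjugate in $\Gamma$. Since $G$ is generated by meridians, $\rho(G)\subset\Gamma$.

A \emph{lasso} is a small oriented normal disk of $B$, together with a path in $S^5\setminus B$ from the basepoint to its boundary. Let $\cL$ be the set of homotopy classes of lassos. The group $G$ acts on $\cL$ with finitely many orbits. Each $q\in\cL$ determines a meridian $\partial q\in G$, and $\partial(hq)=h(\partial q)h^{-1}$.

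\begin{definition}
The covering $f$ is \emph{taut} if $q\mapsto\rho(\partial q)$ is a bijection from $\cL$ to the set of all reflections.
\end{definition}

\subsection{Adding a sheet}\label{sec:sheet}

Let $S\subset N^\circ$ be a point or an embedded sphere, of dimension $k\le2$. After a small isotopy, $f$ embeds $S$ in $S^5\setminus B$. The image is unknotted in $S^5$; for $k=2$ see~\cite{Haefliger}. Choose a thin tubular neighborhood $T=f(S)\times D^{5-k}$ with the standard framing.

Consider the covering $N\sqcup S^5\to S^5$. It has two distinguished sheets over $T$, namely a neighborhood $\nu S$ of $S$ and the copy of $T$ in the new component. Replace these by $f(S)\times A$, where $A\to D^{5-k}$ is the double covering branched along an unknotted $(3-k)$-sphere in the interior. The result is a nonsingular covering of degree $d+1$. As $A\cong S^{4-k}\times I$, its total space is
\begin{equation}\label{eq:sum}
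(N\setminus\nu S)\cup(S^5\setminus T),
\end{equation}
glued by a reflection of the normal spheres.

\begin{lemma}\label{lem:sheet}\leavevmode
\begin{enumerate}
\item The degree can be raised by one without changing $N$. If $N$ is connected and $d\ge2$, the new covering satisfies $\rho(G)=\Gamma$.
\item Theorem~\ref{thm:surgery} holds for 0-spheres and 1-spheres.
\item Surgery on any link of 2-spheres contained in $N^\circ$ yields a manifold with a nonsingular covering onto $S^5$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take $S$ to be a point, so that \eqref{eq:sum} is $N\#S^5$. The old group $G$ is transitive on the old $\Omega$ and fixes the new orbit pointwise. The new meridian acts by some $t_{xy}$ with $y$ in the new orbit. Hence the monodromy group contains $t_{xy}$ for every old $x$, and by \eqref{eq:reflections} it contains every reflection.

If $S$ is a sphere, then $S^5\setminus T\cong D^{k+1}\times S^{4-k}$, so \eqref{eq:sum} is a surgery on $S$. For $k=0$ it is the oriented surgery. For $k=2$ there is only one framing, as $\pi_2SO(3)=0$. The components of a link have disjoint images after a small isotopy, and we use one new sheet for each. This proves (3).

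For $k=1$ there are two framings. We obtain the one for which the stable framing pulled back from $S^5$ extends over the new 2-disk. By (1) we may assume that $R\ne\emptyset$. Isotoping $S$ once across $R$ changes the pulled back framing along $S$, and so gives the other surgery.
\end{proof}

\subsection{Attaching a 1-handle to the branch set}

\begin{lemma}\label{lem:handle}
Suppose that $q,q'\in\cL$ determine the same reflection. Then there is a nonsingular covering $f'\colon N\#(S^2\times S^3)\to S^5$ with the same $\Pi$ and $\Omega$. Moreover, there are surjections $G\to G'$ and $\cL\to\cL'$, compatible with $\rho$, $\partial$ and the actions, under which $q$ and $q'$ have the same image.
\end{lemma}

\begin{proof}
The paths of $q$ and $q'$ combine to give an arc with ends on $B$, which we may take to be embedded. Let $U$ be a thin 5-ball around it. Attach an ambient 1-handle to $B$ inside $U$ to obtain $B'$. Of the two kinds of handle along the arc, choose the one that carries the oriented disk of $q$ to that of $q'$.

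By general position, $G$ and $\cL$ can be computed outside $U$. The group $\pi_1(\partial U\setminus B)$ is free on two meridians, and these are identified in $\pi_1(U\setminus B')\cong\Z$. Hence $G'$ is the quotient of $G$ by the relation $\partial q=\partial q'$. There is also a surjection $\cL\to\cL'$, and it identifies $q$ with $q'$. The action $\rho$ factors through $G'$, so we obtain a nonsingular covering $N'\to S^5$ branched over $B'$.

The two sheets that ramify over $U$ form a copy of $S^1\times D^4$ in $N$, which is replaced by $D^2\times S^3$ in $N'$. So $N'$ is obtained by surgery on a circle. This circle is homotopic to a lift $c$ of the loop $(\partial q)(\partial q')^{-1}$ in $\partial U\setminus B$. The loop bounds a disk in $U\setminus B'$, so the pulled back stable framing along $c$ extends over the surgery disk. The loop also acts trivially on $\Omega$. Thus $c$ with this framing is trivial in $\Pi$, which says that the framing extends over some disk in $N$ bounded by $c$. The two disks form a sphere on which $w_2$ vanishes, and so $N'\cong N\#(S^2\times S^3)$. The surgery kills only the trivial element of $\Pi$, so $\Pi$ and $\Omega$ are unchanged.
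\end{proof}

\subsection{Making the covering taut}

Every handle introduces a new 2-sphere that we will have to remove later. It is therefore important that tautness can be reached in finitely many steps. We use a theorem of Bridson, Howie, Miller and Short~\cite[Theorem A]{BHMS}: a subgroup of a finite direct product of finitely presented groups is finitely presented if it surjects onto the product of each pair of factors.

\begin{proposition}\label{prop:taut}
For some $m\ge0$, the manifold $N\#^m(S^2\times S^3)$ admits a taut covering onto $S^5$ of degree at least five.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:sheet}, assume that $d\ge5$ and $\rho(G)=\Gamma$. Fix $q_0\in\cL$, with reflection $t_{xy}$. Choose a point in each orbit of $\Omega$, starting with $x$ and $y$. The equivariant bijections that preserve every orbit then form the group $\Pi^d$, and $\Gamma_0=\Gamma\cap\Pi^d$ has finite index in $\Gamma$.

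For $g\in\Pi$, the element $t_{xy}^{-1}t_{x,yg}$ has coordinates $(g,g^{-1},1,\dots,1)$. The same holds for any other pair of positions. So $\Gamma_0$ surjects onto each pair of factors, and $\Gamma$ is finitely presented. Let $\Gamma_1\subset\Gamma$ be the centralizer of $t_{xy}$. Then $\Gamma_1\cap\Gamma_0$ consists of the elements of $\Gamma_0$ whose first two coordinates agree. As a subgroup of $\Pi^{d-1}$ it again surjects onto each pair of factors, because $d\ge5$. Hence $\Gamma_1$ is finitely generated.

Since $G$ is finitely generated and $\Gamma$ is finitely presented, $\ker\rho$ is normally generated by finitely many elements $k_j$. Use Lemma~\ref{lem:handle} to impose the following finite list of identifications. In each one, the two lassos have the same reflection.
\begin{enumerate}
\item For one lasso $q$ in each $G$-orbit, identify $q$ with a suitable $hq_0$. This is possible because all reflections are conjugate.
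\item Identify $hq_0$ with $q_0$, where $h$ runs over lifts of a finite generating set of $\Gamma_1$.
\item Identify $k_jq$ with $q$ for all $j$, where $q$ runs over a finite set of lassos that contains $q_0$ and whose meridians generate $G$.
\end{enumerate}
By (1), the new group $G'$ is transitive on $\cL'$. By (3), the $k_j$ are central in $G'$. They therefore generate the kernel of $G'\to\Gamma$, and this kernel fixes $q_0$. By (2), the stabilizer of $q_0$ is the whole preimage of $\Gamma_1$. Thus $\cL'\cong\Gamma/\Gamma_1$, which is the set of reflections.
\end{proof}

\subsection{Cleaning 2-spheres}

The next proposition plays the part that tubing into a dual sphere plays in~\cite[\S2.3]{KM}. Its proof uses the extension theorem of Berstein and Edmonds~\cite[\S6]{BE79}: if $V$ is a compact, connected, oriented 3-manifold with connected boundary, then any simple branched covering $\partial V\to S^2$ of degree at least three extends to a simple branched covering $V\to D^3$. The branch set of the extension is a tangle, possibly with closed components.

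\begin{proposition}\label{prop:clean}
Suppose that $f$ is taut and $d\ge4$. Then every link of 2-spheres in $N$ with trivial normal bundles is isotopic into $N^\circ$.
\end{proposition}

\begin{proof}
We proceed in three steps.
\begin{enumerate}
\item We remove the intersections of a sphere with $R$ by a homotopy.
\item We remove its intersections with the rest of $f^{-1}(B)$ by a homotopy.
\item We replace homotopy by isotopy.
\end{enumerate}

Base $N^\circ$ in the sheet corresponding to an orbit $O\subset\Omega$. By tautness, a reflection $t$ names a unique lasso $q$. Lifting its path gives a based normal disk of $f^{-1}(B)$, and so an element $\langle t\rangle\in\pi_2(N,N^\circ)$. By transversality, these elements generate $\pi_2(N,N^\circ)$. Call $t$ \emph{unramified} if it fixes $O$. In that case the boundary of $\langle t\rangle$ is $\partial q$. Otherwise the disk is normal to $R$, and its boundary is $(\partial q)^2$.

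Reversing orientation gives $\langle t^{-1}\rangle=\langle t\rangle^{-1}$. In a relative second homotopy group, conjugation by an element agrees with the action of its boundary. It follows that the subgroup $K$ generated by the unramified $\langle t\rangle$ is normal, and that
\begin{equation}\label{eq:conj}
\langle s\rangle\langle t\rangle\langle s\rangle^{-1}=\langle sts^{-1}\rangle\qquad\text{whenever $s$ is unramified.}
\end{equation}
Let $\sigma\in\pi_2(N,N^\circ)$ be the class of a sphere with trivial normal bundle.

\subsubsection*{Step (1)}
Fix $x\in O$. The reflections that move $O$ are the $t_{xy}$ with $y\notin O$. The unramified reflections generate a group that is transitive on $\Omega\setminus O$. So by \eqref{eq:conj}, all the $\langle t_{xy}\rangle$ have the same image modulo $K$. By \eqref{eq:reflections}, this image is its own inverse. The sphere meets $R$ in an even number of points, since $R$ is dual to $w_2(N)$. Hence $\sigma\in K$.

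\subsubsection*{Step (2)}
Write $\sigma=\langle t_1\rangle\cdots\langle t_n\rangle$ with every $t_i$ unramified. By inserting cancelling pairs, arrange that the $t_i$ permute the $d-1$ orbits other than $O$ transitively. Since $\sigma$ comes from $\pi_2N$, the product of the corresponding meridians is trivial in $G$. So there is a map $S^2\to S^5$ that meets $B$ transversely in exactly these lassos. Extend it to a map $D^3\to S^5$ transverse to $B$, and pull back $f$.

We obtain a nonsingular covering $V\to D^3$, which has a $\Pi$-structure by Lemma~\ref{lem:structure}. Its boundary consists of a sphere, from the sheet $O$, and a connected surface $\Sigma$ that covers $S^2$ with degree $d-1\geq 3$. Cap off the sphere with a ball. The $\Pi$-structure extends, because $\Fr(S^2)\to\Fr(D^3)$ is an isomorphism on $\pi_1$. Let $V'$ be the component with boundary $\Sigma$.

By the theorem of Berstein and Edmonds, $\Sigma\to S^2$ extends to a simple covering $V'\to D^3$, branched over a tangle $\tau$. Applying Lemma~\ref{lem:structure} to this new covering gives an action of $\pi_1(D^3\setminus\tau)$ on $\Omega\setminus O$. Every meridian acts by a reflection, and the $n$ meridians on the boundary sphere act by $t_1,\dots,t_n$. Send each meridian with reflection $t$ to $\langle t\rangle$. By \eqref{eq:conj} this respects the Wirtinger relations, so it defines a homomorphism $\pi_1(D^3\setminus\tau)\to K$. The product of the boundary meridians is trivial, and therefore $\sigma=1$. That is, the sphere is homotopic into $N^\circ$.

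\subsubsection*{Step (3)}
We now know that the given link is homotopic to a link in $N^\circ$. A generic homotopy of links of 2-spheres in a 5-manifold is an isotopy apart from finitely many crossing changes. Each crossing change can be performed in an arbitrarily thin neighborhood of an arc with ends on the link. When the link lies in $N^\circ$, the arc can be perturbed off the codimension two submanifold $f^{-1}(B)$. So crossing changes preserve the property of being isotopic into $N^\circ$.
\end{proof}

We can now prove the surgery theorem, which we recall.

\begin{surgeryagain}
Suppose that $N$ admits a nonsingular covering onto $S^5$. Then so does any oriented manifold obtained from $N$ by surgery on a 0-sphere or, when $N$ is connected, by surgery on a 1-sphere or a 2-sphere.
\end{surgeryagain}

\begin{proof}
By Lemma~\ref{lem:sheet}, only surgery on a 2-sphere $S$ remains. Choose a taut covering with total space $N\#^m(S^2\times S^3)$ by Proposition~\ref{prop:taut}. The desired manifold is obtained from this total space by surgery on the link consisting of $S$ and one sphere $S^2\times\mathrm{pt}$ in each new summand. Move the whole link off the preimage of the branch set by Proposition~\ref{prop:clean}, and apply Lemma~\ref{lem:sheet}(3).
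\end{proof}

\section{Branchings and the invariant $\lambda$}\label{sec:branchings}

In this section we describe the bundle data carried by a nonsingular covering of a sphere. We show that every closed oriented 5-manifold has such data, with $\lambda=0$.

\subsection{The bundle of a ramification locus}\label{sec:bundle}

Let $R$ be a properly embedded codimension two submanifold of a compact oriented manifold $W$. Write $\nu$ for its normal bundle, $D$ for a tubular neighborhood, and $F$ for the exterior. Let $\bar\nu$ be the plane bundle associated to $\nu$ by $O(2)\to O(2)/\{\pm1\}\cong O(2)$, and let $\bar D$ be its disk bundle. Squaring in each fiber gives a map $p\colon D\to\bar D$. Define a vector bundle $E_R$ over $W$ by gluing $p^*T\bar D$ to $TF$, using the derivative of $p$.

\begin{definition}
A \emph{branching} of $W$ is such a submanifold $R$ together with an oriented stable trivialization of $E_R$. Given a manifold $X$ with a codimension two submanifold $R_X$, a \emph{branching over $(X,R_X)$} also includes a map $r\colon W\to X$ transverse to $R_X$, with $r^{-1}(R_X)=R$.
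\end{definition}

If $R$ is the ramification locus of a nonsingular covering $f\colon W\to S^n$, then $E_R=f^*TS^n$, so $W$ has a branching. Conversely, suppose that $W$ is closed of dimension $n$. A stable trivialization of $E_R$ over $D$ amounts to a trivialization of $TR\oplus\bar\nu$. By Hirsch's theorem~\cite{Hirsch}, it is induced by an immersion of $R$ in $\R^n$ with normal bundle $\bar\nu$, unique up to regular homotopy. When $n=5$, we define $\lambda$ of a branching to be $\lambda$ of this immersion. By the relative form of Hirsch's theorem, $\lambda$ is invariant under cobordism of branchings.

\begin{lemma}\label{lem:classes}
The bundle $E_R$ is oriented, and it has the following properties.
\begin{enumerate}
\item The class $w_2(E_R)+w_2(W)$ is dual to $R$.
\item $p_1(E_R)\equiv p_1(W)\pmod 3$.
\item If $R$ is a standard $\RP^2$ in $S^4$, then $E_R$ is stably $\pm3$ times a generator of $\pi_4BSO$.
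\end{enumerate}
\end{lemma}

\begin{proof}
The difference $TW-E_R$ is pulled back, along the Pontryagin--Thom map, from a stable bundle $\theta$ over the simply connected space $MO(2)$. On $MSO(2)\simeq\mathbb{CP}^\infty$ it restricts to $\xi-\xi^{\otimes2}$, where $\xi$ is the universal line bundle. This restriction has $w_2=c_1(\xi)$ modulo two and $p_1=-3c_1(\xi)^2$. The map $MSO(2)\to MO(2)$ is injective on $H^2(-;\Z/2)$, and on all cohomology with two inverted. This gives (1) and (2). It also shows that for a surface in $S^4$, the number $p_1(\theta)$ is $-3$ times the normal Euler number. A standard $\RP^2$ has normal Euler number $\pm2$, and a generator of $\pi_4BSO$ has $p_1=\pm2$. This gives (3).
\end{proof}

\subsection{Controlling the type II circles}

Klug and Miller~\cite[\S2.5]{KM} construct an immersed 3-ball in a 5-ball, standard near the boundary, whose singular link is a single type II circle. Inserting it into an immersion changes $\lambda$.

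\begin{proposition}\label{prop:exist}
Every closed, connected, oriented 5-manifold $M$ has a branching with $\lambda=0$ in which $R$ is connected and nonorientable.
\end{proposition}

\begin{proof}
By Thom~\cite[Th\'eor\`eme II.26]{Thom}, the class $w_2(M)$ is dual to a submanifold $R_0$. Add a copy of $S^1\times\RP^2$ lying in a ball, and tube the components together. This makes $R_0$ connected and nonorientable. Let $D_0$ and $F_0$ be its neighborhood and exterior.

By Lemma~\ref{lem:classes}, the bundle $E=E_{R_0}$ has a spin structure. Since $D_0$ is homotopy equivalent to a 3-complex, $E$ has a stable trivialization over $D_0$ that induces this spin structure. It determines an immersion $g_0$ of $R_0$. By inserting the ball of Klug and Miller if necessary, arrange that $\lambda(g_0)=0$. This changes the trivialization only over a 3-ball in $R_0$, so the spin structure is unaffected.

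Since $\pi_i\mathrm{Spin}=0$ for $i=0,1,2,4$, the only obstruction to extending the trivialization over $M$ is a class
\[
o\in H^4(M,D_0;\pi_3\mathrm{Spin})\cong H_1(F_0;\Z).
\]
We claim that $o$ is divisible by three. Its image in $H^4(M;\Z)$, when doubled, is $\pm p_1(E)$, which is congruent to $\pm p_1(M)$ modulo three. By Wu's formula, the Steenrod operation $P^1\colon H^1(M;\Z/3)\to H^5(M;\Z/3)$ is multiplication by $\pm p_1(M)$. This operation vanishes on classes of degree one, so $p_1(M)\equiv0\pmod3$. Finally, $R_0$ is connected with nonorientable normal bundle, so the surjection $H_1(F_0)\to H_1(M)$ has kernel of order at most two. The claim follows.

Write $o=3[\gamma]$ for an embedded circle $\gamma$ in the interior of $F_0$. Then the trivialization extends over the complement of a neighborhood $S^1\times D^4$ of $\gamma$. On a normal 3-sphere, it differs from the standard one by $\pm3\in\pi_3SO$.

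Let $P\subset D^4$ be a standard $\RP^2$. The bundle $E_P$ is trivial because $D^4$ is contractible. By Lemma~\ref{lem:classes}(3), a trivialization of it differs from the standard one on $\partial D^4$ by $\pm3$, and we choose between $P$ and its mirror image to match the sign above. This trivialization determines a generic immersion $P\looparrowright\R^4$. Taking the product with $S^1$ and using $S^1\times\R^4\subset\R^5$ gives a branching of $S^1\times D^4$. Every double circle of the product immersion is of type I.

We now have two stable framings of $S^1\times S^3$. Their difference lies in
\[
[S^1\times S^3,SO]\cong\pi_1SO\oplus\pi_3SO.
\]
The second component is zero by construction. We make the first zero by choosing the identification of the neighborhood of $\gamma$ with $S^1\times D^4$. The two pieces then glue to a branching of $M$ along $R_0\sqcup(S^1\times P)$. Intersections between the two immersed components have type I, so $\lambda=0$.

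Lastly, tube the two components together to obtain $R$. The trace of the tubing is a submanifold $V\subset M\times I$, and the trivialization on $M\times0$ extends to a trivialization of $E_V$. This gives a cobordant branching along $R$, which still has $\lambda=0$.
\end{proof}

\section{Reducing the singular link and building the covering}\label{sec:reduce}

\subsection{Eliminating all intersections when $\lambda=0$}

We first prove the embedding theorem.

\begin{embedagain}
Let $g$ be a generic immersion in $\R^5$ of a closed, connected, nonorientable 3-manifold $R$, with normal bundle $\bar\nu$. Then $\lambda(g)=0$ if and only if there exist
\begin{enumerate}
\item an immersed cobordism $V\looparrowright\R^5\times I$ from $g$ to an embedding of some 3-manifold $R'$, and
\item a retraction $V\to R$, covered by a bundle map from the normal bundle of $V$ to $\bar\nu$ that is the identity over $R$.
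\end{enumerate}
\end{embedagain}

\begin{proof}
The condition is necessary because $\lambda$ is a cobordism invariant. So suppose that $\lambda(g)=0$.

Let $Y$ be the Thom space of $\bar\nu$. It is simply connected, and $\pi_2Y=\Z/2$ because $\bar\nu$ is nonorientable. Give it a CW structure with 2-skeleton $S^2$. Let $CY$ be the space of finite configurations in $\R^\infty$ with labels in $Y$, which is a model for $\Omega^\infty\Sigma^\infty Y$~\cite{May}. It is filtered by the number of points, with first stage $Y$ and quotients
\[
D_kY=(E\Sigma_k)_+\wedge_{\Sigma_k}Y^{\wedge k}.
\]

We use the following description, due to Koschorke and Sanderson~\cite{KS}. The group $\pi_5CY=\pi_5^sY$ is the cobordism group of immersed 3-manifolds in $\R^5$ with a bundle map from the normal bundle to $\bar\nu$. The map $S^5\to CY$ records, at each point, the sheets of an immersed tubular neighborhood that pass through that point. Embeddings correspond to maps into $Y$. A generic immersion maps into the second stage of the filtration, and the composite map to $D_2Y$ is the Pontryagin--Thom map of its double curve.

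Let $\beta\in\pi_5CY$ be the class of $g$. We must show that $\beta$ comes from $\pi_5Y$. There are three steps.
\begin{enumerate}
\item The singular link is trivial in $H_1(R;\Z/2)$.
\item It follows that $\beta$ is the sum of an embedded class and a class from $\pi_5^sS^2$.
\item The second summand vanishes when $\lambda(g)=0$.
\end{enumerate}

\subsubsection*{Step (1)}
Push $g$ off itself along a generic normal vector field. The preimage of $g(R)$ under the pushoff is trivial in $H_1(R;\Z/2)$, since $g(R)$ is nullhomologous. This preimage consists of a copy of $L$ and the zero set of the vector field. So $[L]$ is dual to $w_2(\bar\nu)=w_2(R)+w_1(R)^2$, and this class vanishes on every closed 3-manifold.

\subsubsection*{Step (2)}
Let $Y'=Y\cup CS^2\subset CY$, and note that $Y\cap CS^2=S^2$. The quotient $CY/Y'$ is built from the spaces $D_kY/D_kS^2$ with $k\ge2$, whose cells have dimension at least $2k+1$. By the Hurewicz theorem,
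\[
\pi_5(CY,Y')\cong H_5(D_2Y,D_2S^2)\cong H_5(Y\wedge Y,S^2\wedge S^2)_{\Sigma_2}.
\]
Let $x$ be the 2-cell of $Y$. The group on the right is generated by the classes $x\otimes y$, where $y$ is a cellular 3-chain of $Y$. The boundary of such a class in $H_4(D_2S^2)\cong\Z$ is $x\otimes\partial y$.

The image of $\beta$ comes from the class $b\in H_5(D_2Y)$ of the double curve. It is therefore $x\otimes z$ for some \emph{cycle} $z$, and $b$ differs from $x\otimes z$ by a class from $H_5(D_2S^2)$. The transfer of $b$ to $H_5(Y\wedge Y;\Z/2)$ is thus $x\otimes z+z\otimes x$. Under the Thom isomorphism, this transfer is also the class of the 1-manifold
\[
\{(a,a')\in R\times R : a\ne a',\ g(a)=g(a')\},
\]
which projects onto $L$. By Step (1), $z$ is zero in $H_3(Y;\Z/2)\cong H_1(R;\Z/2)$.

Hence $z=2z'+\partial u$ for a cycle $z'$ and a 4-chain $u$. As $H_2Y=\Z/2$, there is a 3-chain $y_0$ with $\partial y_0=2x$. The chains $y_0\otimes z'$ and $x\otimes u$ have boundaries $2x\otimes z'$ and $x\otimes\partial u$. So $x\otimes z=0$, and $\beta$ lifts to some $\beta'\in\pi_5Y'$.

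The pair $(Y,S^2)$ is 2-connected and the pair $(CS^2,S^2)$ is 3-connected. By the Blakers--Massey theorem,
\[
\pi_5(Y,S^2)\to\pi_5(Y',CS^2)
\]
is onto. Choose a preimage of the class of $\beta'$. Its boundary in $\pi_4S^2$ vanishes in $\pi_4CS^2$. The map $\pi_4S^2\to\pi_4^sS^2$ is injective, so the preimage comes from some $\beta_1\in\pi_5Y$. We conclude that
\[
\beta=\beta_1+\iota\circ\beta_0,\qquad\beta_0\in\pi_5^sS^2\cong\Z/24,
\]
where $\iota$ is the inclusion of $S^2$.

\subsubsection*{Step (3)}
The homomorphism $\lambda$ vanishes on $\beta$ and on $\beta_1$, and so it vanishes on $\beta_0$. It is nonzero on $\pi_5^sS^2$, since the ball of Klug and Miller closes up to an immersed 3-sphere with one type II circle. Thus $\beta_0$ is divisible by two. Composition of stable maps is bilinear and $2\iota=0$, so $\iota\circ\beta_0=0$ and $\beta=\beta_1$.
\end{proof}

\subsection{From an embedded branch set to a covering}\label{sec:cover}

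A branching of a closed $n$-manifold is \emph{embedded} if its trivialization near the ramification locus is induced by an embedding in $\R^n$. Away from that locus we have only a stable framing, and not yet a covering. The next proposition supplies the covering, up to cobordism, without creating new double points.

We use the Barratt--Priddy--Quillen theorem~\cite{BP,Segal} in the following form. Let $F$ be a connected space, and set $C_d=E\Sigma_d\times_{\Sigma_d}F^d$. Let $Q_d$ be the degree $d$ component of $\Omega^\infty\Sigma^\infty F_+$. The Pontryagin--Thom construction for finite coverings gives maps $C_d\to Q_d$. After passing to the limit by adding basepoints, the map $C_\infty\to Q_\infty$ is acyclic~\cite{RW}. This means that it is an isomorphism on homology for all local coefficients on the target.

\begin{proposition}\label{prop:cover}
Let $X$ be a closed connected manifold and $R_X$ a nonempty closed submanifold of codimension two. Every embedded branching over $(X,R_X)$ of a closed $n$-manifold $M'$ is cobordant, as a branching over $(X,R_X)$, to one given by a nonsingular covering $N\to S^n$.
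\end{proposition}

\begin{proof}
Let $D$, $\bar D$ and $F$ be as in Section~\ref{sec:bundle} for $R_X\subset X$. The double covering $\partial D\to\partial\bar D$, with the inclusion $\partial D\subset F$, is classified by a map $\partial\bar D\to C_2$. Choose models in which $\bigsqcup C_d\to\bigsqcup Q_d$ is a homomorphism of topological monoids. Define homotopy pushouts
\[
\cB_d=C_d\cup_{\partial\bar D\times C_{d-2}}(\bar D\times C_{d-2}),\qquad
\cB^+_d=Q_d\cup_{\partial\bar D\times Q_{d-2}}(\bar D\times Q_{d-2}),
\]
where the gluing maps add this double covering on the left. Adding a basepoint on the right gives stabilization maps, compatible with the natural maps $\cB_d\to\cB_d^+$.

\subsubsection*{Maps to $\cB_d$ and $\cB_d^+$}
Let $Z$ be $S^n$ or $S^n\times I$, with the stable framing induced from Euclidean space. A map from $Z$ to either space can be made transverse to $R_X\subset\bar D$. The second piece of the pushout then has as preimage a tubular neighborhood $\bar D_B$ of an embedded submanifold $B\subset Z$, with a bundle map $\bar D_B\to\bar D$. Let $D_B\to\bar D_B$ be the pullback of $p\colon D\to\bar D$.

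A map to $\cB_d$ gives a $d$-fold covering of the exterior of $B$ and a $(d-2)$-fold covering of $\bar D_B$, both mapping to $F$. Over $\partial\bar D_B$, the first is the disjoint union of the second with $\partial D_B$. Gluing these two coverings and $D_B$ produces a nonsingular covering of $Z$, with a branching over $(X,R_X)$.

For a map to $\cB^+_d$, the Pontryagin--Thom construction gives the same data, except that the two coverings are replaced by stably framed manifolds mapping to the two pieces of $Z$. The same gluing produces a manifold with a branching over $(X,R_X)$. The two constructions agree for maps that factor through $\cB_d$. Stabilization adds a copy of $Z$ mapping to the basepoint of $F$; for $Z=S^n$ this copy is a framed boundary.

The branching of $M'$ arises in this way. Indeed, write $M'=P\cup D_B$ with $P$ stably framed, where $\bar D_B\subset S^n$ is the given embedding and $P$ maps to $F$. Extend $\partial P\to\partial\bar D_B$ to a map $P\to S^n$ that sends a collar out of $\bar D_B$ and is transverse to $\partial\bar D_B$. Cut $P$ along the preimage of $\partial\bar D_B$, and apply the Pontryagin--Thom construction to the two pieces. This gives a map $\phi\colon S^n\to\cB_d^+$ for some $d$.

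\subsubsection*{The two spaces agree in the limit}
By the Mayer--Vietoris sequence, $\cB_\infty\to\cB^+_\infty$ is acyclic. The kernel of an acyclic map on $\pi_1$ is perfect, and an acyclic map with trivial kernel is a weak equivalence. So it suffices to show that $\pi_1\cB_\infty$ is abelian.

By van Kampen's theorem, $\pi_1\cB_\infty$ is a quotient of $\pi_1C_\infty=\pi_1F\wr\Sigma_\infty$. The boundary of a fiber of $\bar D$ is trivial in this quotient. It is an element $t$ that is supported on two sheets and exchanges them. Conjugation by $t$ carries one copy of $\pi_1F$ onto another, and these copies commute. They therefore have the same image, which is abelian. Conjugating $t$ by permutations shows that all copies have this same image. Every transposition differs from a conjugate of $t$ by an element of the base group, so this image is the whole quotient.

It follows that some stabilization of $\phi$ is homotopic to a map that factors through $\cB_{d'}$ for a finite $d'$. The homotopy gives the required cobordism, after capping off the spheres added by stabilization.
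\end{proof}

\subsection{Recovering the manifold}

We now assemble the pieces.

\begin{mainagain}
Every closed, connected, oriented 5-manifold admits a nonsingular covering onto $S^5$.
\end{mainagain}

\begin{proof}
Let $M$ be such a manifold. Choose a branching along $R\subset M$ as in Proposition~\ref{prop:exist}, and regard it as a branching over $(M,R)$ by the identity map.

Apply Theorem~\ref{thm:embed} to obtain $V$. Let $D_V$ be the pullback of the disk bundle $D\to R$ along the retraction $V\to R$. Attach $D_V$ to $M\times I$ along $D\times1$. The resulting cobordism maps to $M$, and the preimage of $R$ is $(R\times I)\cup V$. The immersion of $V$ extends the stable trivialization over $D_V$. So this is a cobordism over $(M,R)$ from our branching to an embedded one. Follow it by the cobordism of Proposition~\ref{prop:cover}.

We obtain an oriented cobordism $W$ from $M$ to the total space $N$ of a nonsingular covering of $S^5$, together with a retraction $r\colon W\to M$. By Lemma~\ref{lem:classes}(1), the class $w_2(W)$ is dual to $r^{-1}(R)$ and $w_2(M)$ is dual to $R$. Hence $w_2(W)=r^*w_2(M)$. Choose a spin structure on $TW-r^*TM$.

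Now perform surgeries in the interior of $W$, extending $r$ and this spin structure. Using 0-spheres, make $W$ connected. The kernel of $r_*$ on $\pi_1$ is normally finitely generated, so using circles we make $r_*$ an isomorphism on $\pi_1$. The kernel of $r_*$ on $\pi_2$ is then
\[
\pi_2(W,M)\cong H_2(W,M;\Z[\pi_1M]),
\]
which is a finitely generated module. Since $w_2(W)$ vanishes on it, its generators are represented by disjoint 2-spheres with trivial normal bundles. After surgery on these, the pair $(W,M)$ is 2-connected.

Wall~\cite[Theorem 3]{Wall} showed that an $m$-dimensional cobordism that is $k$-connected relative to one end, with $k\le m-4$, can be built on that end without handles of index at most $k$. Here $m=6$ and $k=2$. Turned upside down, $W$ is built on $N$ with handles of index at most three. Cancel any 0-handles and attach the rest in order of index. The level reached after the 1-handles is connected. So $M$ is obtained from $N$ by surgeries of the kinds allowed in Theorem~\ref{thm:surgery}, and therefore admits a nonsingular covering onto $S^5$.
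\end{proof}

\section{Additional discussion}\label{sec:discussion}

The nonorientable 3-manifolds in our construction cannot be avoided. This is an instance of the characteristic class restrictions studied in~\cite{BE78,Brand79}.

\begin{example}
Suppose that $M\to S^5$ is a nonsingular covering with orientable branch set $B$. The normal bundle of $B$ is trivial, so the normal Euler class of the ramification locus is 2-torsion. The computation in Lemma~\ref{lem:classes} then shows that $p_1(M)$ is torsion. Thus every nonsingular covering $S^1\times K3\to S^5$ has a nonorientable branch set.
\end{example}

Proposition~\ref{prop:cover} has no restriction on dimension, which gives the corollary from the introduction.

\begin{coragain}
For every closed, connected, oriented, stably parallelizable $n$-manifold $M$, there is a nonsingular covering $N\to S^n$ together with a degree one map $N\to M$.
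\end{coragain}

\begin{proof}
Choose distinct points $a,b\in S^2$, and take $X=M\times S^2$ and $R_X=M\times\{a\}$. A stable framing of $M$, with the map $M\to M\times\{b\}$, is an embedded branching over $(X,R_X)$ with empty ramification locus. Proposition~\ref{prop:cover} gives a nonsingular covering $N\to S^n$ and a map $N\to X$ whose projection to $M$ is cobordant to the identity.
\end{proof}

Our argument gives no control on the number of sheets. By the cup length bound of~\cite{BE78}, the 5-torus requires at least five.

\begin{question}
Is there a bound, independent of $M$, on the degree needed in Theorem~\ref{thm:main}?
\end{question}

In higher dimensions the double points no longer form a link, and the spheres to be surgered meet the branch set in more than isolated points. So neither Theorem~\ref{thm:embed} nor Theorem~\ref{thm:surgery} carries over as it stands.

\begin{question}
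Which closed oriented manifolds of dimension six or seven admit nonsingular coverings onto a sphere? Does every stably parallelizable manifold admit one?
\end{question}

\end{document}
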